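# Exact 2-means below $2^{\omega n/3}$, and at arbitrary precision

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aman, Karthik C. S. and Punna solved Euclidean 2-means on $n$ points in time $2^{\omega n/3+o(n)}$, where $\omega$ is the matrix multiplication exponent, provided the coordinates are integers of magnitude $2^{o(n)}$. Their bound was $1.7297^n$, and the recent bound $\omega\le 9/4$ lowers it to $1.6818^n$. We give a randomized algorithm whose exponent is strictly below $\omega/3$ for every possible value of $\omega$. With $\omega\le 9/4$ it runs in time $1.672^n$. A second algorithm removes the restriction on the coordinates: it solves 2-means on arbitrary rational inputs in expected time $O^*(1.776^n)$, without matrix multiplication. Both algorithms maximize any quadratic function of $n$ Boolean variables, so they also apply to Max-Cut.

## 1. Introduction

In Euclidean $k$-means we are given $p_1,\dots,p_n\in\mathbb Q^D$. We seek a partition into $k$ clusters that minimizes the sum of squared distances from the points to the centroids of their clusters. The dimension $D$ is unrestricted, and $O^*$ hides factors polynomial in the binary length of the input.

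### Previous results

**Small coordinates.** Aman, Karthik C. S. and Punna [1] adapted Williams' Max-Cut algorithm [2] to solve 2-means in time $2^{\omega n/3+o(n)}\operatorname{poly}(D)$, for integer coordinates of magnitude $2^{o(n)}$. With $\omega\le2.371552$ [3] the base is $1.7297$. With OpenAI's bound $\omega\le 9/4$ [4] it becomes $2^{3/4}\approx1.6818$. The exponent $\omega/3$ is still the one quoted for Max-Cut and clique detection in November 2026 [5, 6]. The announced refutations of the Exponential Time Hypothesis do not improve dense instances through the standard reductions; see [7].

**Large coordinates.** The time in [1, 2] is polynomial in the magnitude of the numbers, not in their length. For $O(n)$-bit coordinates, Williams' reduction produces a minimum-weight triangle problem on $N=2^{n/3}$ vertices. The subcubic $(\min,+)$-product of Alman and Vassilevska Williams [8], improved to $\tilde O(N^{2.9964})$ by Saha and Ye [9], then gives about $1.998^n$.

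**General $k$.** The $2^n$ subset-convolution bound mentioned in [1] also needs small numbers. For arbitrary rational input, the best bound we know in the literature is the $O^*(3^n)$ dynamic program. It is recalled by Tan [10], who obtains $2^{o(n)}$ when $D=(\log n)^{o(1)}$.

### New results

Let $H$ be the binary entropy function, and put

$$
\kappa=\frac58-\log_2\frac{33}{32}=0.580605\ldots,\qquad
\mu=\frac{5\omega+2-H(3/8)}{16+\kappa}=\frac{5\omega+1.04556\ldots}{15+1.58060\ldots}.
$$

Since $1.0456/1.5806<2/3\le\omega/3$, we have $\mu<\omega/3$, even if $\omega=2$.

**Theorem 1.** Fix $\varepsilon>0$. Let $E$ be a quadratic polynomial in $n$ variables with integer coefficients whose absolute values sum to at most $W$. A maximizer of $E$ on $\{0,1\}^n$ can be found, with probability at least $1-2^{-n}$, in time $2^{(\mu+\varepsilon)n}\operatorname{poly}(W)$.

In particular, using $\omega\le9/4$, 2-means with integer coordinates of magnitude $2^{o(n)}$ can be solved in time $1.672^n\operatorname{poly}(D)$.

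The numerical bound follows from $\mu<0.741564<\log_2 1.672$. With only the value of $\omega$ used in [1], the base is below $1.716$.

**Theorem 2.** A quadratic polynomial with arbitrary rational coefficients can be maximized on $\{0,1\}^n$ by a zero-error algorithm in expected time $O^*(1.776^n)$. The same holds for 2-means on arbitrary rational points.

**Theorem 3.** With $k$ part of the input, $k$-means on arbitrary rational points can be solved by a zero-error algorithm in expected time $O^*(2.805^n)$.

| Problem | Previous base | New base |
|---|---|---|
| 2-means, coordinates $2^{o(n)}$ | $1.6818$ [1, 4] | $1.672$ |
| 2-means, large coordinates | about $1.998$ [2, 9] | $1.776$ |
| $k$-means, large coordinates | $3$ | $2.805$ |

Theorems 1 and 2 apply directly to Max-Cut and Max-2-SAT. They also apply to 2-min-sum with a given distance matrix, the other objective studied in [1].

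**Scope.** Our algorithms are randomized and use exponential space. We do not break $2^n$ for $k\ge3$. The bibliography of [11] lists a manuscript titled *The k-Clique hypothesis is dead, for good*, which we have not been able to consult. An $N^{ck}$-time algorithm for $k$-clique would give exponent $c$ for small weights, and Theorem 1 improves on that only if $c>\mu$. That reduction does not cover the large weights of Theorems 2 and 3.

## 2. From 2-means to quadratic optimization

After clearing denominators, the numbers $\Delta_{ij}=\|p_i-p_j\|^2$ are integers of polynomial length. A nonempty cluster $C$ has cost $\Delta(C)/|C|$, where $\Delta(C)=\sum_{\{i,j\}\subseteq C}\Delta_{ij}$.

Write $|x|$ for the number of ones in $x\in\{0,1\}^n$. Let $M=1+n\sum_{i<j}\Delta_{ij}$. For $1\le s<n$ define

$$
E_s(x)=-\sum_{i<j}\Delta_{ij}\big[(n-s)x_ix_j+s(1-x_i)(1-x_j)\big]-M(|x|-s)^2 .
$$

If $|x|\ne s$, then $E_s(x)\le -M$. If $|x|=s$, then $E_s(x)>-M$, and $-E_s(x)$ is $s(n-s)$ times the cost of the partition defined by $x$. Hence maximizing the $n-1$ polynomials $E_s$ solves 2-means.

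For integer coordinates of magnitude $2^{o(n)}$, these polynomials have $W=2^{o(n)}D$. It therefore suffices to prove the statements about quadratic polynomials in Theorems 1 and 2.

## 3. Proof of Theorem 1

A matrix product sums $K^3$ terms at cost about $K^\omega$, which is exponent $\omega/3$. Fast subset convolution [12] sums over the $3^d$ tripartitions of a $d$-element set at cost about $2^d$, which is the better exponent $\log_32<2/3$. We move part of the search into a tripartition sum. Interpolation first turns one interaction into a convolution on $\mathbb Z^d$. A binary linear code then cuts that convolution exactly into tripartition sums.

We use two standard facts. The exponent $\omega$ is the same over $\mathbb Q$ and $\mathbb C$ [13]. So, for fixed $\varepsilon>0$ and every sufficiently large prime $p$, two $K\times K$ matrices over $\mathbb F_p$ can be multiplied with $O(K^{\omega+\varepsilon})$ field operations. A matrix can also be inverted, or found to be singular, within the same bound [14].

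### 3.1 Evaluating a structured sum

Let $d$ be a positive multiple of $8$, and set

$$
h=5d/8,\qquad K=32^d,\qquad \ell=\lfloor\kappa d\rfloor .
$$

The definition of $\kappa$ gives

$$
2^\ell\,33^d\,2^{-h}\le K. \tag{1}
$$

Fix a matrix $\Gamma\in\mathbb F_2^{h\times d}$. Call $u\in\{0,1\}^d$ *good* if $|u|=d-h$ and the $h$ columns of $\Gamma$ indexed by the zeros of $u$ are linearly independent. For vectors $y$ and $v$, write $y^v=\prod_i y_i^{v_i}$.

Let the index $a$ range over a set divided into $2^\ell$ groups $\mathcal A_g$, each of size $K$. Let the indices $b$ and $c$ each range over a set of size $K$.

**Proposition 4.** Suppose we are given tables $F(a,b)$, $G(a,c)$, $P(u,b,c)$ over $\mathbb F_p$, and points $y(a)\in\mathbb F_p^d$. Define the $K\times K$ matrices

$$
V_g=\big(y(a)^v\big)_{a\in\mathcal A_g,\ v\in\{0,\dots,31\}^d}.
$$

With $2^dK^{\omega+\varepsilon}\operatorname{poly}(d)$ field operations, we can either find that some $V_g$ is singular or compute

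$$
Z=\sum_{a,b,c}\ \sum_{u\text{ good}}F(a,b)\,G(a,c)\,P(u,b,c)\,y(a)^u .
$$

*Proof.* **Step 1: interpolation.** Invert each $V_g$, stopping if one is singular. For all $g$ and $b$, compute coefficients $A_{g,b}(v)$ such that

$$
F(a,b)=\sum_{v\in\{0,\dots,31\}^d}A_{g,b}(v)\,y(a)^v\qquad(a\in\mathcal A_g).
$$

For all $g$ and $c$, compute

$$
B_{g,c}(w)=\sum_{a\in\mathcal A_g}G(a,c)\,y(a)^w\qquad(w\in\{0,\dots,32\}^d).
$$

Extend both arrays by zero to $\mathbb Z^d$. Then, for every $u\in\{0,1\}^d$,

$$
\sum_{a\in\mathcal A_g}F(a,b)G(a,c)\,y(a)^u=\sum_vA_{g,b}(v)\,B_{g,c}(v+u). \tag{2}
$$

Each group needs one inversion and $1+\lceil(33/32)^d\rceil$ products of $K\times K$ matrices. By (1), there are $O(2^h)$ inversions and products in all.

**Step 2: tiling.** Choose $\sigma\in\mathbb F_2^h$ to minimize the size of

$$
\Lambda=\{t\in\{-1,0,\dots,31\}^d:\ \Gamma t\equiv\sigma\pmod 2\}.
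$$

This takes time $33^d\operatorname{poly}(d)$, and by averaging $|\Lambda|\le33^d2^{-h}$. By (1), there are at most $K$ pairs $(g,t)$ with $t\in\Lambda$.

Fix a good $u$ and a vector $v\in\{0,\dots,31\}^d$. The columns of $\Gamma$ at the zeros of $u$ form a basis of $\mathbb F_2^h$. So exactly one $\beta\in\{0,1\}^d$ with support disjoint from that of $u$ satisfies $\Gamma(v-\beta)\equiv\sigma$. Thus $v$ has exactly one representation $v=t+\beta$ with $t\in\Lambda$ and $\beta$ disjoint from $u$.

Put $\gamma=\mathbf 1-u-\beta$, so that $v+u=t+\mathbf 1-\gamma$. Recall that $A_{g,b}$ vanishes outside $\{0,\dots,31\}^d$. The right side of (2) therefore equals

$$
\sum_{t\in\Lambda}\ \sum_{\substack{\beta,\gamma\in\{0,1\}^d\\ u+\beta+\gamma=\mathbf 1}}A_{g,b}(t+\beta)\,B_{g,c}(t+\mathbf 1-\gamma). \tag{3}
$$

The same set $\Lambda$ serves every good $u$.

**Step 3: the tripartition transform.** The equation $u+\beta+\gamma=\mathbf 1$ holds exactly when all coordinates of the left side are odd and their sum is $d$. For good $u$, its indicator is therefore

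$$
\big[\,|\beta|+|\gamma|=h\,\big]\cdot2^{-d}\sum_{s\in\{0,1\}^d}(-1)^{|s|+s\cdot u+s\cdot\beta+s\cdot\gamma}. \tag{4}
$$

For $s\in\{0,1\}^d$ and $0\le j\le h$, define the matrices

$$
\begin{aligned}
\hat P_s(b,c)&=\sum_{u\text{ good}}(-1)^{s\cdot u}P(u,b,c),\\
\hat A_{s,j}\big(b,(g,t)\big)&=\sum_{|\beta|=j}(-1)^{s\cdot\beta}A_{g,b}(t+\beta),\\
\hat B_{s,j}\big((g,t),c\big)&=\sum_{|\gamma|=h-j}(-1)^{s\cdot\gamma}B_{g,c}(t+\mathbf 1-\gamma).
\end{aligned}
$$

Each has at most $K$ rows and $K$ columns. Fast Walsh–Hadamard transforms compute all of them with $2^dK^2\operatorname{poly}(d)$ operations. Combining (2), (3) and (4) gives

$$
Z=2^{-d}\sum_{j=0}^h\ \sum_{s\in\{0,1\}^d}(-1)^{|s|}\sum_{b,c}\hat P_s(b,c)\,\big(\hat A_{s,j}\hat B_{s,j}\big)(b,c).
$$

This needs $(h+1)2^d$ products of matrices of order at most $K$. ∎

### 3.2 The optimization algorithm

Let $d$ be the least positive multiple of $8$ with $16d+\ell\ge n$. Then $d=n/(16+\kappa)+O(1)$. Add dummy variables to reach $16d+\ell$ variables, and split an assignment as

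$$
(x,a,b,c)\in\{0,1\}^{d}\times\{0,1\}^{5d+\ell}\times\{0,1\}^{5d}\times\{0,1\}^{5d}.
$$

Divide the values of $a$ arbitrarily into $2^\ell$ groups of size $K$. Choose a sufficiently large prime $p$ with $O(n+\log W)$ bits such that

$$
p>2\big(31dK\,2^\ell(2W+1)+d+3\big). \tag{5}
$$

Such a prime can be found in randomized polynomial time.

**One trial.** Choose $e\in\{0,1\}^d$ and $\Gamma\in\mathbb F_2^{h\times d}$ uniformly and independently. Substitute $x=e\oplus u$, so each $x_i$ becomes $u_i$ or $1-u_i$. The polynomial remains quadratic. Sorting its monomials gives

$$
E(e\oplus u,a,b,c)=E_1(a,b)+E_2(a,c)+E_3(u,b,c)+\langle\phi(a),u\rangle,
$$

where the $E_i$ are integer-valued and $\phi(a)\in\mathbb Z^d$.

For all $a,b,c$ and $1\le i\le d$, choose independent uniform elements $\rho_a,\rho'_b,\rho''_c,\xi_i(a)$ of $\mathbb F_p$. Keep them fixed for the trial. For each $z\in\{1,\dots,2W+1\}$, apply Proposition 4 with

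$$
F=\rho_a\rho'_b\,z^{E_1},\qquad G=\rho''_c\,z^{E_2},\qquad P=z^{E_3},\qquad y_i(a)=\xi_i(a)\,z^{\phi_i(a)}.
$$

Abandon the trial if a singular matrix occurs. Otherwise we obtain $2W+1$ values of the Laurent polynomial $Z(z)=\sum_{\theta=-W}^W C_\theta z^\theta$, where

$$
C_\theta=\sum_{\substack{a,b,c,\ u\text{ good}\\ E(e\oplus u,a,b,c)=\theta}}\rho_a\,\rho'_b\,\rho''_c\,\xi(a)^u .
$$

Recover the coefficients by interpolation. Output the largest $\theta$ with $C_\theta\ne0$, if there is one.

**Correctness.** Every output is a value attained by $E$. Fix a maximizer $(x^*,a^*,b^*,c^*)$, with value $\theta^*$. A uniform square matrix over $\mathbb F_2$ is invertible with probability more than $1/4$. Hence $x^*\oplus e$ is good with probability at least

$$
\frac14\binom d{3d/8}2^{-d}\ \ge\ \frac{2^{-(1-H(3/8))d}}{4(d+1)}.
$$

Fix $e$ and $\Gamma$ for which it is good, and regard the random field elements as indeterminates.

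* Distinct tuples $(a,b,c,u)$ give distinct monomials. So $C_{\theta^*}$ is a nonzero polynomial of degree at most $d+3$.
* Fix $g$ and $z$. In the Leibniz expansion of $\det V_g$, distinct bijections $a\mapsto v(a)$ give distinct monomials $\prod_a\xi(a)^{v(a)}$, each with a nonzero coefficient. So $\det V_g$ is a nonzero polynomial of degree at most $31dK$.

By (5) and the Schwartz–Zippel lemma, with probability at least $1/2$ neither $C_{\theta^*}$ nor any of the $2^\ell(2W+1)$ determinants vanishes. The trial then outputs $\theta^*$.

**Running time.** Taking the largest output of $2^{(1-H(3/8))d}\operatorname{poly}(n)$ trials gives $\theta^*$ with error probability at most $4^{-n}$. The total time is

$$
2^{(1-H(3/8))d}\cdot2^d\cdot2^{5(\omega+\varepsilon)d}\operatorname{poly}(n,W)\ \le\ 2^{(\mu+\varepsilon)n}\operatorname{poly}(W).
$$

To recover a maximizer, fix the variables one at a time, using $n$ further calls in which the fixed variables are kept as dummies. The total error probability is at most $(n+1)4^{-n}\le2^{-n}$. This proves Theorem 1. ∎

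## 4. Proof of Theorem 2

The main tool answers many linear perturbations of one function.

**Proposition 5.** Suppose we are given a table $f:\{0,1\}^d\to\mathbb Z$ and queries $\phi_1,\dots,\phi_N\in\mathbb Z^d$, with all entries of at most $B$ bits. A zero-error algorithm finds a maximizer of $f(u)+\langle\phi_j,u\rangle$ for every $j$ in total expected time

$$
\big(4^d+N(3/2)^d\big)\operatorname{poly}(d,B,\log N).
$$

To deduce Theorem 2, clear denominators and split the variables into $u\in\{0,1\}^d$ and $v\in\{0,1\}^{n-d}$. Write

$$
E(u,v)=f(u)+\langle\phi(v),u\rangle+f'(v).
$$

Apply the proposition to the $2^{n-d}$ queries $\phi(v)$, and take the best resulting pair $(u,v)$. The expected time is $O^*(4^d+2^n(3/4)^d)$. With $d=\lceil n/\log_2(16/3)\rceil$, both terms have base $4^{1/\log_2(16/3)}<1.776$.

It remains to prove the proposition. We may assume $d\ge1$. For a function $g$ on a finite set $R\subset\mathbb Z^d$, a *$\psi$-maximizer of $g$* is a point of $R$ that maximizes $g(r)+\langle\psi,r\rangle$.

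### 4.1 Candidate lists

Knowing a maximizer of one function restricts the maximizers of any other. The next lemma is a form of the fact that a vertex of a Minkowski sum decomposes uniquely. It is analogous to Voronoi's bound on the relevant vectors of a lattice, used algorithmically in [15].

**Lemma 6.** Let $R,U\subseteq\{0,1\}^d$, $g:R\to\mathbb Z$ and $f:U\to\mathbb Z$. With $|R||U|\operatorname{poly}(d)$ arithmetic operations we can construct lists $\mathcal L(r)\subseteq U$, for $r\in R$, such that:

1. $\sum_r|\mathcal L(r)|=|R+U|$;
2. for every $\psi$ and every $\psi$-maximizer $r$ of $g$, the list $\mathcal L(r)$ contains a $\psi$-maximizer of $f$.

*Proof.* For each $s\in R+U$, select the pair $(r,u)$ with $r+u=s$ that maximizes $g(r)+f(u)$. Break ties in favor of the lexicographically largest $u$. Put $u$ in $\mathcal L(r)$. One scan of $R\times U$ does this, and property 1 is immediate.

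Let $r$ be a $\psi$-maximizer of $g$, and let $u$ be the lexicographically largest $\psi$-maximizer of $f$. Suppose $r'+u'=r+u$. Add the inequalities

$$
g(r)+\langle\psi,r\rangle\ge g(r')+\langle\psi,r'\rangle,\qquad
f(u)+\langle\psi,u\rangle\ge f(u')+\langle\psi,u'\rangle .
$$

The linear terms cancel, leaving $g(r)+f(u)\ge g(r')+f(u')$. If equality holds, then $u'$ is also a $\psi$-maximizer, so it is lexicographically at most $u$. Hence $(r,u)$ was selected. ∎

For $R=U=\{0,1\}^d$ the average list has length $(3/2)^d$. However, the queries might concentrate on the few long lists. We prevent this by choosing $g$ so that it spreads the queries evenly.

### 4.2 Spreading the queries

Such a function $g$ describes a power diagram with balanced cells, as in [16]. We compute one with a variant of Bertsekas' auction algorithm [17]. Allowing slack in the capacities makes the auction fast.

**Lemma 7.** Suppose there are $m$ sites and $Cm$ items, and item $j$ has an integer value $a_{jr}\in[-2^b,2^b]$ for site $r$. In time $m^2\operatorname{poly}(C,b,\log m)$ we can find integer prices $\pi_r$ and an assignment of items to sites such that:

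* each site receives at most $(b+2)C$ items;
* each item $j$ is at a site where $a_{jr}-\pi_r$ is within $1$ of its maximum over all sites;
* $0\le\pi_r\le 3\cdot2^{b+1}\big((b+2)\ln m+1\big)$.

*Proof.* Call an item *$\delta$-satisfied* if $a_{jr}-\pi_r$ at its site is within $\delta$ of the maximum. We use phases $t=0,\dots,b+1$. After phase $t$, every item is $2^{b+1-t}$-satisfied and every site has at most $(t+1)C$ items. For phase $0$, take zero prices and any assignment with $C$ items per site.

In phase $t\ge1$, put $\delta=2^{b+1-t}$ and $L=(t+1)C$. Keep the prices and unassign all items. Repeat the following step while some item is unassigned.

> Put an unassigned item $j$ at a site $r$ maximizing $a_{jr}-\pi_r$, and mark it *fresh*. If $r$ now holds $L+1$ items, do two things. First, if they are all fresh, raise $\pi_r$ by $\delta$ and mark them all *stale*. Second, unassign one stale item from $r$.

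Prices only rise, and the price of a site never rises while it holds a stale item. So fresh items are $0$-satisfied and stale items are $\delta$-satisfied. Between steps, a site whose price has risen in this phase holds exactly $L$ items.

Let $\pi^0$ be the prices at the start of the phase. Define the *level* of $r$ as $(\pi_r-\pi^0_r)/\delta$. Suppose item $j$ is now at $r$ and ended the previous phase at $r_0$. Then

$$
a_{jr}-\pi_r\ge a_{jr_0}-\pi_{r_0}-\delta,\qquad
a_{jr_0}-\pi^0_{r_0}\ge a_{jr}-\pi^0_r-2\delta .
$$

Adding these shows that the level of $r_0$ is at least the level of $r$ minus $3$.

Let $m_q$ be the number of sites of level at least $q$. For $q\ge3$, count the items at these sites according to their previous sites. This gives

$$
(t+1)C\,m_q\le tC\,m_{q-3}.
$$

Hence $m_{3q}\le m\,e^{-q/(t+1)}$, and no level ever exceeds $3((t+1)\ln m+1)$. Summing over the phases gives the price bound.

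Fresh items are never unassigned, so at most $L+1$ items arrive at a site while it stays at one level. Each phase therefore ends after $m\operatorname{poly}(C,b,\log m)$ steps. Each step scans $m$ sites. ∎

Now fix a nonempty collection of queries, and put

$$
\eta=\frac1{16d},\qquad S=\frac{3\cdot4^d}{\eta}.
$$

A *perturbation* of a query $\phi$ is $\psi=Sd\,\phi+\xi$, where $\xi$ is uniform in $\{0,\dots,S-1\}^d$. We have $0\le\langle\xi,u\rangle<Sd$, and the original data are integers. So every $\psi$-maximizer of $Sd\,f$ is a $\phi$-maximizer of $f$.

Let $\mathcal D$ be the distribution of a perturbation of a uniformly chosen query. Choose $b=O(B+d)$ so that $|\langle\psi,r\rangle|\le2^b$ for all perturbations $\psi$ and all $r\in\{0,1\}^d$. Let $Q_i=\{0,1\}^i\times\{0\}^{d-i}$.

**Lemma 8.** For $0\le i<d$, in time $4^i\operatorname{poly}(d,B)$ we can construct $g_i:Q_i\to\mathbb Z$ with $O(B+d)$-bit values such that the following holds with probability at least $1-\eta$. For every $T\subseteq Q_i$,

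$$
\Pr_{\psi\sim\mathcal D}\big[\text{some $\psi$-maximizer of $g_i$ lies in }T\big]\le\frac{(b+2)|T|}{2^i}+3\eta. \tag{6}
$$

*Proof.* Let $m=2^i$. Choose $b'=O(B+d)$ so that the price bound in Lemma 7 is less than $2^{b'}$; that bound does not depend on $C$. Set

$$
C=\big\lceil\eta^{-2}\big(b'+3+\log_2(1/\eta)\big)\big\rceil .
$$

Draw $Cm$ independent samples $\psi_j$ from $\mathcal D$. Apply Lemma 7 with sites $Q_i$ and values $a_{jr}=\langle\psi_j,r\rangle$. Put $g_i(r)=-\pi_r$.

For a fixed integer function $g:Q_i\to(-2^{b'},0]$ and a set $T\subseteq Q_i$, define two events concerning $\psi$:

* $\mathcal E(g,T)$: some $\psi$-maximizer of $g$ lies in $T$.
* $\mathcal N(g)$: two distinct sites have values of $g(r)+\langle\psi,r\rangle$ that differ by at most $1$.

Two distinct sites differ in some coordinate. With everything else fixed, at most three values of $\xi$ in that coordinate bring their values within $1$ of each other. Thus $\Pr[\mathcal N(g)]\le3\cdot4^d/S=\eta$.

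There are at most $2^{(b'+2)m}$ events of these two kinds. By Hoeffding's inequality and a union bound, all their sample frequencies are within $\eta$ of their probabilities, except with probability at most

$$
2^{(b'+2)m}\cdot2e^{-2\eta^2Cm}\le\eta .
$$

Assume that they are. Then $\mathcal N(g_i)$ has sample frequency at most $2\eta$. Every sample outside $\mathcal N(g_i)$ has a unique maximizer, and Lemma 7 assigned it to that site. So $\mathcal E(g_i,T)$ has sample frequency at most $(b+2)|T|/m+2\eta$. This gives (6). ∎

### 4.3 Proof of Proposition 5

We work in rounds. In each round, define $\mathcal D$ from the queries that are still unanswered. Construct $g_0,\dots,g_{d-1}$ by Lemma 8, and put $g_d=Sd\,f$.

For each $i<d$, apply Lemma 6 to $g_i$ and $g_{i+1}$. The resulting lists $\mathcal L_i(r)$ have total length $|Q_i+Q_{i+1}|=2\cdot3^i$. All this preprocessing takes time $4^d\operatorname{poly}(d,B,\log N)$.

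Put $\tau=2(b+2)/\eta$. Call $\mathcal L_i(r)$ *long* if it has more than $\tau(3/2)^i$ elements. For each $i$, at most $2^{i+1}/\tau$ lists are long.

For each unanswered query, draw a new perturbation $\psi$ and start at the only point $r$ of $Q_0$. For $i=0,\dots,d-1$:

* If $\mathcal L_i(r)$ is long, postpone the query to the next round.
* Otherwise, replace $r$ by an element $u\in\mathcal L_i(r)$ that maximizes $g_{i+1}(u)+\langle\psi,u\rangle$.

By Lemma 6 and induction, after step $i$ the point $r$ is a $\psi$-maximizer of $g_{i+1}$. So every query that is not postponed is answered correctly, whatever the random choices. Each query costs $(3/2)^d\operatorname{poly}(d,B)$ per round.

With probability at least $1-d\eta=15/16$, inequality (6) holds for all $i$. In that case, take $T$ to be the set of sites with long lists. A uniformly chosen query is postponed at step $i$ with probability at most $2(b+2)/\tau+3\eta=4\eta$. It is therefore postponed with total probability at most $4d\eta=1/4$.

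Each round thus answers an expected fraction of at least $\frac{15}{16}\cdot\frac34>\frac12$ of the remaining queries. The expected number of rounds is $O(1+\log N)$. This proves Proposition 5 and Theorem 2. ∎

## 5. Proof of Theorem 3

Multiply all $\Delta_{ij}$ by $n!$, so that the divisions by cluster sizes below give integers. For $X\subseteq[n]$, let $\mathrm{OPT}_j(X)$ be the least cost of a partition of $X$ into at most $j$ clusters, with $\mathrm{OPT}_j(\emptyset)=0$. The table $\mathrm{OPT}_1$ is computed directly. For nonempty $X$ and $j\ge2$,

$$
\mathrm{OPT}_j(X)=\min_{\emptyset\ne C\subseteq X}\Big\{\mathrm{OPT}_{j-1}(X\setminus C)+\frac{\Delta(C)}{|C|}\Big\}. \tag{7}
$$

Fix a set $U$ of $d$ points. Enumerate the four parameters

$$
J=X\cap U,\qquad A=X\setminus(C\cup U),\qquad s=|C|,\qquad q=|C\setminus U|,
$$

subject to $s\ge1$ and $0\le s-q\le|J|$. What remains to be chosen is a set $Y=C\setminus U\subseteq[n]\setminus(U\cup A)$ of size $q$, and a set $I=C\cap U\subseteq J$ of size $s-q$. The set $X=J\cup A\cup Y$ does not depend on $I$. The expression in (7) equals

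$$
\Big[\mathrm{OPT}_{j-1}\big(A\cup(J\setminus I)\big)+\frac{\Delta(I)}s\Big]+\sum_{i\in I}\ \sum_{l\in Y}\frac{\Delta_{il}}s+\frac{\Delta(Y)}s .
$$

The bracket is a table indexed by $I\subseteq J$. Add a sufficiently large penalty, of polynomial bit length, to its entries with $|I|\ne s-q$. Each $Y$ contributes a linear function of the indicator vector of $I$, plus a constant. After a change of sign, one call to Proposition 5 in dimension $|J|$ therefore finds the best $I$ for every $Y$. Keeping the least value found for each $X$ evaluates (7).

Up to polynomial factors, the expected time for one value of $j$ is

$$
\sum_{J\subseteq U}\ \sum_{A\subseteq[n]\setminus U}\Big(4^{|J|}+2^{n-d-|A|}(3/2)^{|J|}\Big)=5^d\,2^{n-d}+(5/2)^d\,3^{n-d}.
$$

With $d=\lceil n\log_3(3/2)\rceil$, both terms have base $2\cdot(5/2)^{\log_3(3/2)}<2.805$. There are at most $n$ values of $j$, and the stored minimizers give an optimal partition. Splitting a cluster never increases the cost, so the partition can be made to have exactly $k$ clusters. ∎
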